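\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Hh}{\dot H^{1/2}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}

\begin{document}

\title[Return to equilibrium for a Hartree gas]{Return to equilibrium for large perturbations\\ of a two-dimensional Hartree gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

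\begin{abstract}
We study the defocusing Hartree equation for infinitely many fermions in the plane, around the Fermi--Dirac state at any positive temperature. The perturbation has finite relative entropy and may be arbitrarily large. We prove that the mean-field potential resolves into finitely many stationary potentials. If the interaction satisfies $0\le\hat w\le4$, there are none and every solution returns to equilibrium. For an interaction of any strength, this also holds for all data of small free energy. The proof probes the solution with fast wave packets, and classifies stationary states through a bilinear estimate and the Lieb--Thirring inequality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Long time dynamics of an infinite Fermi gas}

In the mean-field regime, infinitely many fermions can be described by a random field $X$ solving
\begin{equation}\label{eq:X}
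i\pa_tX=-\Delta X+\big(w*\E|X|^2\big)X,
\end{equation}
see \cite{dS,CdS1}, or by its covariance $\gamma=\E|X\rangle\langle X|$, which solves
\begin{equation}\label{eq:H}
i\pa_t\gamma=[-\Delta+V,\gamma],\qquad V=w*(\rho_\gamma-\rho_{\gamma_f}).
\end{equation}
Here $\rho_\gamma(x)=\gamma(x,x)$, and a constant has been subtracted from the potential. In this paper $x\in\R^2$, and $w$ is a real even Schwartz function with $\hat w\ge0$. The equilibrium is
\[
\gamma_f=f(-\Delta),\qquad f(E)=\frac1{1+e^{\beta(E-\mu)}},\qquad\beta>0,\ \mu\in\R.
\]
It is the covariance of a homogeneous Gaussian solution $Y$ of \eqref{eq:X}. Lewin and Sabin \cite{LS1} proved that \eqref{eq:H} is globally well posed for data $0\le\gamma(0)\le1$ whose entropy $\mathcal H(\gamma(0),\gamma_f)$ relative to $\gamma_f$ is finite. The free energy
\[
\mathcal F=\mathcal H(\gamma,\gamma_f)+\frac12\int V(\rho_\gamma-\rho_{\gamma_f})
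\]
is conserved. They asked for the weak limit of $\gamma(t)$.

They answered this in the plane for perturbations that are small in the Schatten class $\mathfrak S^{4/3}$ \cite{LS2}. Small data scattering in higher dimensions is due to Chen, Hong and Pavlovi\'c \cite{CHP}. For \eqref{eq:X} it is due to Collot and de Suzzoni, for $d\ge4$ in \cite{CdS1} and for $d=2,3$ in \cite{CdS2}. Later works reach zero temperature \cite{Ha}, critical spaces \cite{BHS}, pointwise decay \cite{Yo} and the exchange term \cite{NY}, in dimensions $d\ge3$.

All these scattering results are perturbative. Two questions are singled out in \cite[Section 2]{LS2}: whether smallness can be removed, and whether it can at least be measured by the relative entropy. We answer both for the weak limit, in the dimension of \cite{LS2}.

\subsection{Statement of the results}

\begin{theorem}[Return to equilibrium]\label{th:1}
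Let $\gamma$ solve \eqref{eq:H} on $\R^2$, with $0\le\gamma(0)\le1$ of finite relative entropy. Assume one of the following:
\begin{itemize}
\item $\|\hat w\|_\infty\le4$, with no restriction on the datum;
\item $\mathcal F\le\epsilon$, where $\epsilon=\epsilon(f,w)>0$, with no restriction on the size of $w$.
\end{itemize}
Then for all $\varphi,\psi\in L^2(\R^2)$, as $t\to\pm\infty$,
\[
\sup_{x\in\R^2}\big|\an{\varphi(\cdot-x),(\gamma(t)-\gamma_f)\psi(\cdot-x)}\big|\to0,\qquad\int_t^{t+1}\|V(s)\|_\infty\,ds\to0.
\]
\end{theorem}

For large data and strong interactions, other limits must be allowed. A \emph{stationary state} is a time-independent solution of \eqref{eq:H} with $0\le\gamma\le1$, $V\in\bigcap_mH^m$, and $(\gamma-\gamma_f)\an\nabla$ Hilbert--Schmidt.

\begin{theorem}[Resolution into stationary states]\label{th:2}
Let $\gamma$ solve \eqref{eq:H} on $\R^2$, with $0\le\gamma(0)\le1$ of finite relative entropy, and let $t_n\to\pm\infty$. After extraction of a subsequence, there are an integer $0\le J\le C(f,w)\mathcal F$, stationary states with potentials $V^1,\dots,V^J\ne0$, and points $x_n^j$ with $|x_n^j-x_n^k|\to\infty$ for $j\neq k$, such that
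\[
\int_0^1\Big\|V(t_n+t)-\sum_{j=1}^JV^j(\cdot-x_n^j)\Big\|_\infty dt\to0.
\]
Every stationary state has a potential $V=O(|x|^{-5/4})$, and differs from $f(-\Delta+V)$ only by the occupation numbers of eigenfunctions of $-\Delta+V$ with energy $\le0$.
\end{theorem}

\begin{remark}
If $X(0)$ is a centred circular Gaussian field with covariance $\gamma(0)$, then so is $X(t)$ with covariance $\gamma(t)$. Theorem \ref{th:1} then says that $X(t)$ converges in law to $Y$, in the sense of finite dimensional distributions.
\end{remark}

\begin{remark}
The threshold $4$ does not depend on the temperature or on the density, and we do not claim that it is optimal. The proofs apply to the larger class of bounded solutions of Definition \ref{def:b}. In that class some threshold is necessary: Section \ref{sec:ex} constructs a nontrivial stationary state for a suitable $w$.
\end{remark}

\begin{remark}
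We obtain no rate of convergence, and we do not prove that $\gamma(t)-\gamma_f$ scatters. Positive temperature is essential to the method, which needs particles of arbitrarily high velocity.
\end{remark}

Here is the idea of the proof. A time-dependent potential changes the energy of the fast particles of the gas that cross it. Unless this change is undone later, it uses up part of the finite relative entropy. So in the limit $t\to\infty$ fast particles keep their energy, and their phase shifts then show that $V$ is stationary.

The difficulty is that we only know $V\in L^\infty_tL^2_x$. A planar wave packet decays like $1/t$, so its interaction with $V$ is not integrable in time. We use the equation to show that $V$ is the sum of a slowly varying part, a small part, and a part carried by a sparse subset of space-time. Most rays miss this set.

A second difficulty is that $L^2$ potentials can have positive eigenvalues \cite{IJ}. We exclude them by proving that self-consistent potentials have short range.

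Several tools are borrowed. Recovering a potential from fast wave packets is the method of Enss and Weder \cite{EW}, and the phase correction of Section \ref{sec:wp} goes back to Dollard \cite{Do}. The smoothing estimate \eqref{eq:kato} is a form of one in \cite{CHP}, and we use it as in velocity averaging \cite{GLPS}. The analysis of the linear term follows \cite{LS2,CdS1}. Lemma \ref{lem:bil} is inspired by the Radon transform identities of Planchon and Vega \cite{PV}. The example is a quantum counterpart of the holes of \cite{BGK}, built on the Gagliardo--Nirenberg problem of \cite{We} and on Fourier rearrangement \cite{LeS}.

Section \ref{sec:tool} collects basic estimates, and Section \ref{sec:pr} reduces the theorems to two propositions. The first is proved in Sections \ref{sec:lin} to \ref{sec:wp}, and the second in Section \ref{sec:st}. Section \ref{sec:end} concludes, and Section \ref{sec:ex} contains the example.

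\subsection*{Notations}

\begin{notation}[Frequencies]
We set $\hat g(k)=\int e^{-ik\cdot x}g$, $p=-i\nabla$ and $H_0=-\Delta$. The operator $\Pi_K$ is a smooth cut-off to $|p|\lesssim K$, equal to $1$ on $|p|\le K$. For dyadic $\lambda\le1$, $P_\lambda$ is a real Littlewood--Paley projection, and $P_1$ carries all frequencies $\gtrsim1$.
\end{notation}

\begin{notation}[Operators]
We write $Q=\gamma-\gamma_f$ and $\U_tB=e^{-itH_0}Be^{itH_0}$. The kernel of $B$ at $(x,y)$ is also written $B(X,z)$, with $X=\frac{x+y}2$ and $z=x-y$. Its Fourier transform in $X$ is $\hat B(k,z)$, and $\rho[B]=B(\cdot,0)$. Thus $\widehat{\U_tB}(k,z)=\hat B(k,z-2tk)$. The kernel of $\gamma_f$ is a radial Schwartz function $h(z)$.
\end{notation}

\section{Toolbox}\label{sec:tool}

\begin{lemma}
Uniformly in $z\in\R^2$ and $K\ge2$,
\begin{gather}
\iint|k|\,|\hat B(k,z-2tk)|^2\,dk\,dt\lesssim\|B\an p^{3/4}\|_\HS^2,\label{eq:kato}\\
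\|\rho[\U_s[V,B]]\|_2\lesssim|s|^{-1}\|V\|_2\|B\|_\HS,\label{eq:disp}\\
\|(B\Pi_K)(\cdot,z)\|_2\lesssim(\log K)^{1/2}\|B\an p\|_\HS.\label{eq:triv}
\end{gather}
\end{lemma}

\begin{proof}
We have $\hat B(k,z)=c\int e^{iz\cdot\xi}\,b(\xi+\frac k2,\xi-\frac k2)\,d\xi$, where $b$ is the kernel in momentum variables. For \eqref{eq:kato}, use Plancherel in $t$, which is dual to the component of $\xi$ along $k$, and Cauchy--Schwarz in the other component. Cauchy--Schwarz in $\xi$ gives \eqref{eq:triv}. Finally \eqref{eq:disp} follows by duality from $\|ge^{-isH_0}V\|_\HS=(4\pi|s|)^{-1}\|g\|_2\|V\|_2$.
\end{proof}

Let $V\in L^\infty(\R;H^m)$ for all $m$ be real, and let $U(t,s)$ be the propagator of $H_0+V(t)$. Suppose that $\gamma(t)=U(t,0)\gamma(0)U(0,t)$ and $\sup_t\|Q(t)\an p\|_\HS<\infty$. Then $[V,\gamma]\an p$ is bounded in $\HS$. By Duhamel's formula and \eqref{eq:kato}, $\rho[Q\Pi_K]$ converges to a limit $\rho_Q$, and
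\begin{equation}\label{eq:tail}
\|\rho_Q-\rho[Q\Pi_K]\|_{L^2(I;\Hh)}\lesssim K^{-1/4}\qquad\text{if }|I|=1.
\end{equation}
This defines $\rho_\gamma-\rho_{\gamma_f}$. Recall that $\Hh(\R^2)\subset L^4$.

\begin{definition}\label{def:b}
Such a $\gamma$ is a \emph{bounded solution} if $0\le\gamma\le1$ and $V=w*\rho_Q$.
\end{definition}

By \cite[Theorem 2]{LS1}, data of finite relative entropy give global solutions with conserved $\mathcal F$. Klein's inequality in \cite{LS1} reads $\|Q\an p\|_\HS^2\lesssim\mathcal H(\gamma,\gamma_f)$. Also $\|V\|_{H^m}^2\lesssim\int\hat w|\hat\rho_Q|^2$. These solutions are therefore bounded, with
\begin{equation}\label{eq:apriori}
\|Q(t)\an p\|_\HS^2+\|V(t)\|_{H^m}^2\le C(f,w,m)\,\mathcal F.
\end{equation}
From now on $\gamma$ is a bounded solution, and implicit constants may depend on $f$, $w$ and its bounds.

The function $w*\rho[Q\Pi_K]$ is Lipschitz in time with values in every $H^m$, by the equation for $Q$. With \eqref{eq:tail} this gives
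\begin{equation}\label{eq:equi}
\lim_{s\to0}\ \sup_{t_0}\int_{t_0}^{t_0+1}\|V(t+s)-V(t)\|_\infty\,dt=0.
\end{equation}

We also use the following known results.
\begin{itemize}
\item If $V$ is real, bounded and $o(1/|x|)$, then $H_0+V$ has no positive eigenvalue \cite{Ka}.
\item Orthonormal functions on $\R^2$ satisfy the Lieb--Thirring inequality \cite{FHJN}
\begin{equation}\label{eq:LT}
\sum_j\|\nabla\psi_j\|_2^2\ge K_{\rm LT}\Big\|\sum_j|\psi_j|^2\Big\|_2^2,\qquad K_{\rm LT}=\frac{2\pi}{1.456}>4.
\end{equation}
\item For $q\ge2$, $\|a(x)b(p)\|_{\mathfrak S^q}\lesssim\|a\|_q\|b\|_q$ \cite{Si}.
\item For self-adjoint $A,B$ and Lipschitz $F$, the Birman--Solomyak formula \cite{BS} gives $\|F(A)-F(B)\|_\HS\le\|F'\|_\infty\|A-B\|_\HS$.
\end{itemize}

\section{Principle}\label{sec:pr}

By time reversal it suffices to consider $t\to+\infty$. Let $t_n\to+\infty$ and $x_n\in\R^2$. Let $(\gamma_n,V_n)$ be the solution translated so that $(t_n,x_n)$ becomes the origin.

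By \eqref{eq:equi} and the bounds on $V$, a subsequence satisfies $V_n\to V_\infty$ in $L^1_{\rm loc}(\R;L^\infty_{\rm loc})$, and $Q_n(0)$ converges weakly in $\HS$. The propagators then converge strongly, so $Q_n(t)\rightharpoonup Q_\infty(t)$ for every $t$. Truncated densities pass to the limit and \eqref{eq:tail} is uniform. Hence $\gamma_\infty=\gamma_f+Q_\infty$ is a bounded solution with potential $V_\infty$. We call it a \emph{limit solution}.

\begin{proposition}\label{pr:A}
The potential of a limit solution does not depend on time. If it vanishes, then $\gamma_\infty=\gamma_f$.
\end{proposition}

\begin{proposition}\label{pr:B}
Let $\gamma$ be a stationary state and $H=H_0+V$. Then $V=O(|x|^{-5/4})$ and
\[
\gamma=f(H)+\sum_j\delta_j|\psi_j\rangle\langle\psi_j|,\qquad H\psi_j=E_j\psi_j,\quad E_j\le0,\quad|\delta_j|\le1,
\]
with $(\psi_j)$ orthonormal. If $V\ne0$, then $\|\hat w\|_\infty\sup_j|\delta_j|\ge K_{\rm LT}$.
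\end{proposition}

\section{Linear term}\label{sec:lin}

The operator $[V,\gamma_f]$ has the kernel $(V(x)-V(y))h(x-y)$, so
\begin{equation}\label{eq:comm}
\widehat{[V,\gamma_f]}(k,z)=2i\sin(k\cdot z/2)\,h(z)\hat V(k).
\end{equation}
Its contribution to $\rho_Q$ in Duhamel's formula is therefore $-G\star V$, where
\[
\widehat{G\star V}(t,k)=\int_0^\infty G(s,k)\hat V(t-s,k)\,ds,\qquad G(s,k)=2\sin(s|k|^2)h(2sk).
\]
Let $\chi(\omega,k)=\int_0^\infty e^{-i\omega s}G(s,k)\,ds$ be the Lindhard function. Its static value is
\[
\chi_0(k)=\chi(0,k)=-\frac1{4\pi^2}\int_{\R^2}\int_0^1f'\big((1-t)|\xi|^2+t|\xi+k|^2\big)\,dt\,d\xi.
\]
It is smooth and positive, its derivatives grow at most polynomially, and $\chi_0(0)=f(0)/4\pi$.

\begin{lemma}\label{lem:lin}
We have $|1+\hat w\chi|\ge c>0$ for $\operatorname{Im}\omega\le0$ and $k\ne0$. Moreover:
\begin{enumerate}
\item If $W$ vanishes for $t<0$ and $W+w*(G\star W)=g$ on $[0,\tau]$, then $\|W\|_{L^2([0,\tau];\Hh)}\lesssim\|g\|_{L^2([0,\tau];\Hh)}$, uniformly in $\tau$.
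\item Let $m_\lambda=P_\lambda(k)\hat w/(1+\hat w\chi)$. For each multi-index $\alpha$, the multiplier $(k/\lambda)^\alpha m_\lambda$ is convolution with a finite measure on $\R^{1+2}$, of mass bounded uniformly in $\lambda\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g_0(u)=(2\pi)^{-2}\int f(u^2+v^2)\,dv$ and
\[
q_k(u)=|k|^{-1}\big(g_0(u-|k|/2)-g_0(u+|k|/2)\big),\qquad q_0=-g_0'.
\]
These functions are odd, and positive for $u>0$. With $\nu=\omega/2|k|$ and $\operatorname{Im}\nu<0$,
\[
\chi=\frac12\int\frac{q_k(u)}{u-\nu}\,du=\frac12\int\frac{u\,q_k(u)}{u^2-\nu^2}\,du.
\]
For real $\nu$ we get $\operatorname{Im}\chi=-\frac\pi2q_k(\nu)$. So $\chi$ is real only when $\nu\in i\R$, and it is then positive. The function $1+\hat w\chi$ is continuous in $(\nu,k)$, never vanishes, and tends to $1$ at infinity. This proves the lower bound. The Laplace transform and Plancherel give (1).

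For (2), write $m_\lambda=P_\lambda\hat w-P_\lambda\hat w^2\chi/(1+\hat w\chi)$ and rescale $(\omega,k)=\lambda(\omega',k')$. The function $\lambda^{-1}G(s/\lambda,\lambda k')$ vanishes at $s=0$ and is Schwartz in $s\ge0$. Its bounds are uniform in $\lambda$ and polynomial in $|k'|\gtrsim1$. After two integrations by parts in $s$, all derivatives of the second term of $m_\lambda$ are $O(\an{\omega'}^{-2}\an{k'}^{-N})$. Its kernel is thus integrable.
\end{proof}

\section{The quadratic term and the sparseness of the potential}\label{sec:quad}

In this section $\ell$ is large, $M=\ell^{1/10000}$, and $I$ is any time interval of length $\ell$.

\begin{proposition}\label{pr:sparse}
There is a union $\mathcal Z$ of space-time cubes, of sides $L_i\in[\ell^{1/2}M,\ell]$ with $\sum L_i^2\lesssim\ell^2M^{-2}$, such that
\[
\Big\|\sum_{\lambda\ge\ell^{-9/10}}P_\lambda V\Big\|_{L^2((I\times\R^2)\setminus\mathcal Z)}\lesssim\ell^{1/2}M^{-1/3}.
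\]
\end{proposition}

We need two lemmas. The first shows that $V$ is integrable up to a small error.

\begin{lemma}\label{lem:ab}
For $\ell^{-9/10}\le\lambda\le1$ we have $P_\lambda V=a_\lambda+b_\lambda$, where for $|\alpha|\le2$ and all $t$,
\[
\|\pa_x^\alpha a_\lambda(t)\|_1\lesssim\lambda^{|\alpha|-1}M^2,\qquad\|\pa_t\pa_x^\alpha a_\lambda(t)\|_1\lesssim\lambda^{|\alpha|}M^3,
\]
and $\|b_\lambda\|_{L^2(I\times\R^2)}\lesssim\ell^{1/2}M^{-1/2}\log\ell$.
\end{lemma}

\begin{proof}
Let $T=M/\lambda\le\ell$ and $Q_M=\Pi_MQ\Pi_M$. Write Duhamel's formula between $t-\tau$ and $t$, and average over $\tau\in[T,2T]$. With $\varpi(s)=\min(1,(2-s/T)_+)$, this gives $\rho_Q+G\star V=r_1+r_2+r_3+r_4$, where
\begin{align*}
r_1&=\frac1T\int_T^{2T}\rho[\U_\tau Q(t-\tau)]\,d\tau,\qquad r_2=((1-\varpi)G)\star V,\\
r_3&=-i\int_0^\infty\varpi(s)\rho\big[\U_s[V,Q-Q_M](t-s)\big]ds,\\
r_4&=-i\int_0^\infty\varpi(s)\rho\big[\U_s[V,Q_M](t-s)\big]ds.
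\end{align*}
Set $a_\lambda=m_\lambda r_4$ and $b_\lambda=m_\lambda(r_1+r_2+r_3)$. By Lemma \ref{lem:lin}(2) it suffices to estimate the $r_j$ at frequency $\lambda$, uniformly in $I$.

By Cauchy--Schwarz in $\tau$ and \eqref{eq:kato}, $\|r_1\|_{L^2(I;\Hh)}^2\lesssim\ell/T$. At frequency $\lambda$ its $L^2$ norm is thus $O(\ell^{1/2}M^{-1/2})$. For $r_2$, use $\int_T^\infty|G|\,ds\lesssim M^{-1}$ when $|k|\gtrsim\lambda$.

In $r_3$ we have $\|Q-Q_M\|_\HS\lesssim M^{-1}$. By \eqref{eq:disp}, the range $s\ge\ell^{-2}$ contributes $O(M^{-1}\log\ell)$ in $L^2_x$ at each time. By Cauchy--Schwarz and \eqref{eq:kato}, the range $s\le\ell^{-2}$ contributes $O(\ell^{-1/2})$ in $L^2(I;\Hh)$, which is acceptable.

Finally $S=[V,Q_M]$ has trace norm $O(M)$, while $pS$ and $Sp$ have trace norm $O(M^2)$. Since $\|\rho[B]\|_1\le\|B\|_{\mathfrak S^1}$, we get $\|r_4\|_1\lesssim MT$. Differentiate $r_4$ after the substitution $t'=t-s$, and use $\pa_s\rho[\U_sS]=-\operatorname{div}\rho[\U_s(pS+Sp)]$. At frequency $\lambda$ the result is $O(M+\lambda M^2T)=O(M^3)$ in $L^1$.
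\end{proof}

The second lemma shows that a quiet region stays quiet for a long time.

\begin{lemma}\label{lem:quiet}
Let $\eta$ be small, $\tau=\eta^{-3}$ and $L=\eta^{-56}$. If $\|1_{B(x_0,2L)}Q(t_0)\|_\HS\le\eta$, then
\[
\|V\|_{L^2([t_0,t_0+\tau];L^4(B(x_0,L)))}\lesssim\eta^{1/4}.
\]
\end{lemma}

\begin{proof}
Take $(t_0,x_0)=0$, $J=[0,\tau]$, $\vartheta=\eta^7$ and $K=\vartheta^{-6}$.

\emph{Step 1: localisation.} Cut $\{L\le|x|\le2L\}$ into $\vartheta^{-2}$ annuli of width $K$. One of them, $A$, satisfies $\int_J\|V\|_{H^3(A)}^2\lesssim\tau\vartheta^2$. Let $\zeta$ be a radial cut-off which passes from $1$ to $0$ inside $A$, at scale $K$. Set $B=\zeta Q\Pi_K\zeta$ and $W=\zeta^2V$. Then
\begin{equation}\label{eq:B}
i\pa_tB=[H_0+W,B]+[W,\gamma_f]+\mathcal E,\qquad W=w*\rho[B]+e.
\end{equation}
The terms of $\mathcal E$ have the following sizes in the norm $\|\cdot\an p^{3/4}\|_\HS$:
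\begin{itemize}
\item those containing $[H_0,\zeta]$ or $[\gamma_f,\zeta]$ are $O(K^{3/4}/K)$;
\item those containing $[V,\Pi_K]$ or $[V,\gamma_f](1-\Pi_K)$ are $O(K^{-1/4})$;
\item the term $[(1-\zeta^2)V,B]$ is $O(\|V\|_{H^3(A)})$.
\end{itemize}
Hence $\int_J\|\mathcal E\an p^{3/4}\|_\HS\lesssim\tau\vartheta\le\eta$. Next,
\[
e=\zeta^2w*(\rho_Q-\rho[Q\Pi_K])+[\zeta^2,w*]\,\rho[Q\Pi_K].
\]
Multiplication by $\zeta^2$ has norm $\lesssim1+\|\nabla\zeta\|_2\lesssim\vartheta^{-1}$ on $\Hh$. The commutator is $O(K^{-1})$ from $L^2$ to $H^1$. By \eqref{eq:tail} and \eqref{eq:triv}, $\|e\|_{L^2(J;\Hh)}\lesssim\eta$. By interpolation, $\|B(0)\an p^{3/4}\|_\HS\lesssim\eta^{1/4}$.

\emph{Step 2: the quadratic term.} On $J'=[0,\tau']\subset J$, define
\[
b=\sup_{J'}\|B\|_\HS,\qquad y=\|W\|_{L^2(J';\Hh)},\qquad Y=\sup_z\big\||k|^{1/2}\hat B(t,k,z)\big\|_{L^2(J'\times\R^2)},
\]
and $\Lambda=\log(1/\eta)$. Let $S=[W,B]$ and $k=\kappa\omega$ with $|\omega|=1$. In Duhamel's formula for $\hat B(t,k,z)$, the contribution of $S$ is, up to a constant,
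\[
\mathcal N=\frac1\kappa\int_0^{2\kappa t}\hat S\Big(t-\frac r{2\kappa},\kappa\omega,z-r\omega\Big)dr.
\]
Let $y_*(t)$ be the supremum of the $L^2$ norms of $W(t)$ on straight lines. Apply Minkowski's inequality in $r$, Plancherel in $\kappa$, and Cauchy--Schwarz on the lines orthogonal to $\omega$. This gives
\[
\big\||k|^{1/2}\mathcal N\big\|_{L^2_{t,k}}\lesssim\int_0^\infty\Big(\int_{J'}y_*(t)^2\int_{S^1}\|B(t,\cdot,z-r\omega)\|_2^2\,d\omega\,dt\Big)^{1/2}dr.
\]
Only an interval of $r$ of length $O(L)$ contributes. For $r\le\eta$ use \eqref{eq:triv}. For $r\ge\eta$ use Cauchy--Schwarz with the weights $r^{\pm1/2}$. The right side is then $\lesssim\Lambda^{1/2}(b+\eta)\|y_*\|_{L^2(J')}$.

By Bernstein's inequality in one variable, $y_*$ is bounded by the $\dot B^{1/2}_{2,1}$ norm of $W$. Frequencies outside $[\eta^6,\eta^{-6}]$ contribute $O(\eta^3)$ to this norm. So $\|y_*\|_{L^2(J')}\lesssim\Lambda^{1/2}y+\eta$, and
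\[
\big\||k|^{1/2}\mathcal N\big\|_{L^2_{t,k}}\lesssim\Lambda(b+\eta)(y+\eta).
\]

\emph{Step 3: bootstrap.} By \eqref{eq:kato}, the datum and $\mathcal E$ contribute $O(\eta^{1/4})$ to $Y$. By \eqref{eq:comm}, the term $[W,\gamma_f]$ contributes $O(y)$. At $z=0$ we move this term to the left side and apply Lemma \ref{lem:lin}(1) to bound $y$. Altogether
\[
y+Y\lesssim\eta^{1/4}+\Lambda(b+\eta)(y+\eta).
\]
The term $[H_0+W,B]$ in \eqref{eq:B} does not change $\|B\|_\HS$. By \eqref{eq:comm},
\[
|\Tr B^*[W,\gamma_f]|\lesssim\iint|z||h(z)|\,|k||\hat W(k)||\hat B(k,z)|\,dk\,dz.
\]
Therefore $b^2\lesssim\eta^2+\eta b+yY$. As long as $b\le\eta^{1/8}$, these inequalities give $y+Y+b\lesssim\eta^{1/4}$. By continuity this holds on $J$. We conclude with $\Hh\subset L^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sparse}]
First let $\lambda\le M^{-10}$. Tile $I\times\R^2$ by cubes of side $1/\lambda$. Lemma \ref{lem:ab} and the rescaled embedding $W^{1,1}_tW^{2,1}_x\subset L^\infty$ show that the suprema of $|a_\lambda|$ on these cubes have sum $O(\lambda^2\ell M^3)$. So $|a_\lambda|\le\lambda M^{-3}$ outside $O(\lambda\ell M^6)$ cubes. Outside them,
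\[
\int|a_\lambda|^2\,dx\le\lambda M^{-3}\|a_\lambda\|_1\lesssim M^{-1}.
\]
Enlarge the exceptional cubes to side $\max(1/\lambda,\ell^{1/2}M)$ and put them in $\mathcal Z$. Summed over $\lambda$, they contribute $O(\ell^{19/10}M^6+\ell^2M^{-2})$ to $\sum L_i^2$.

Now let $V'=a+b$ be the sum of the $P_\lambda V=a_\lambda+b_\lambda$ with $\lambda>M^{-10}$. Take $\eta=M^{-60}$, so that $\tau,L\le\ell^{1/2}$ in Lemma \ref{lem:quiet}. Tile $I\times\R^2$ by boxes $J\times S$, with $|J|=\tau$ and $S$ a square of side $L/2$. Call a box good if the hypothesis of that lemma holds at the start of $J$ and the centre of $S$.

For each $J$ there are $O(\eta^{-2})$ bad boxes, hence $O(\ell\eta)$ in total. Enlarge them to cubes of side $\ell^{1/2}M$ and put them in $\mathcal Z$. They contribute $O(\ell^2M^{-58})$ to $\sum L_i^2$.

The multiplier defining $V'$ has a kernel that decays rapidly beyond the distance $M^{10}$. So $\|V'\|_{L^2(J;L^4(S))}\lesssim\eta^{1/4}$ on good boxes. Sobolev embedding on unit cubes gives
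\[
\sum_{J,S}\|a\|_{L^2(J;L^{4/3}(S))}\lesssim\ell\,\sup_t\big(\|a\|_{W^{1,1}}+\|\pa_ta\|_{W^{1,1}}\big)\lesssim\ell M^{12}.
\]
Since $|V'|^2\le2|V'||a|+|b|^2$, the integral of $|V'|^2$ over the good boxes is $\lesssim\ell M^{-3}+\ell M^{-1}\log^4\ell$. Summing over the $O(\log\ell)$ frequencies ends the proof.
\end{proof}

\section{Wave packets}\label{sec:wp}

\subsection{Modified free evolution}

Let $\D_\tau m(x)=(4\pi i\tau)^{-1}e^{i|x|^2/4\tau}m(x/2\tau)$. Then $\|\D_\tau m\|_2=\|m\|_2/2\pi$, and
\begin{equation}\label{eq:D}
\begin{gathered}
\|e^{-i\tau H_0}\varphi-\D_\tau\hat\varphi\|_2\lesssim|\tau|^{-1}\|\Delta\hat\varphi\|_2,\\
(i\pa_\tau+\Delta)\D_\tau m=\D_\tau\Big(i\pa_\tau m+\frac{\Delta m}{4\tau^2}\Big).
\end{gathered}
\end{equation}

Fix $s\in\R$, $x_0\in\R^2$ and a large $\sigma$. For $\ell=2^j\sigma$ and $\ell\le\tau<2\ell$, let $V^{\rm low}=\sum_{\lambda<\ell^{-9/10}}P_\lambda V(s+\tau)$. Define
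\[
\Theta(\tau,v)=\int_\sigma^\tau V^{\rm low}(\tau',x_0+2\tau'v)\,d\tau'.
\]
Bernstein's inequality gives $|\pa_v^\alpha\Theta|\lesssim\tau^{(1+|\alpha|)/10}$. Hence $\|e^{-i\Theta}\|_{C^2}\lesssim\tau^{2/5}$.

\begin{lemma}\label{lem:mod}
Let $R\ge1$, $\hat\varphi\in C_c^\infty(B(0,R))$ and $u(\tau)=\D_\tau(e^{-i\Theta}\hat\varphi)(\cdot-x_0)$. With $c=1/30000$, for all $\tau\ge\sigma$,
\[
\big\|U(s+\tau,s+\sigma)e^{-i\sigma H_0}\varphi(\cdot-x_0)-u(\tau)\big\|_2\lesssim R\|\hat\varphi\|_{C^2}\,\sigma^{-c},
\]
uniformly in $s$ and $x_0$. The analogous statement holds for $\tau\le-\sigma$.
\end{lemma}

\begin{proof}
Let $\|\hat\varphi\|_{C^2}=1$. At $\tau=\sigma$ use \eqref{eq:D}. On $[\ell,2\ell]$ apply Proposition \ref{pr:sparse} with $I=s+[\ell,2\ell]$.

The $v\in B(0,R)$ whose ray $(s+\tau,x_0+2\tau v)$ meets the $i$-th cube form a set of diameter $O(RL_i/\ell)$. Mollifying at scale $\ell^{-1/2}M$, we find a function $0\le\xi(v)\le1$ that vanishes on all these sets and satisfies
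\[
\|1-\xi\|_2\lesssim RM^{-1},\qquad|\nabla^j\xi|\lesssim(\ell^{1/2}/M)^j.
\]
Let $\tilde u=\D_\tau(\xi e^{-i\Theta}\hat\varphi)(\cdot-x_0)$. Then $\|\tilde u-u\|_2\lesssim RM^{-1}$ and $|\tilde u|\lesssim1/\ell$, and $\tilde u$ vanishes on $\mathcal Z$. The phase cancels $V^{\rm low}$, so \eqref{eq:D} gives
\[
\int_\ell^{2\ell}\|(i\pa_\tau-H_0-V)\tilde u\|_2\,d\tau\lesssim RM^{-2}+M^{-1/3}.
\]
By unitarity, the error grows by $O(R\ell^{-c})$ on $[\ell,2\ell]$. Sum over $\ell$. Negative times are treated in the same way.
\end{proof}

\subsection{No radiation at late times}

Let $F$ be Lipschitz on $[0,1]$, with $|F|\le1$ and $\theta=F\circ f$ smooth. Put
\[
\Gamma(t)=F(\gamma(t)),\qquad\Gamma_f=\theta(H_0),\qquad Q_F=\Gamma-\Gamma_f.
\]
Then $\Gamma(t)=U(t,s)\Gamma(s)U(s,t)$, $\|Q_F\|\le2$ and $\sup_t\|Q_F\|_\HS<\infty$. The constant in the next lemma does not depend on the last quantity.

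\begin{lemma}\label{lem:norad}
Let $s_n\to+\infty$, $x_n\in\R^2$ and $\hat\varphi\in C_c^\infty(B(0,R))$. Put $A=R\|\hat\varphi\|_{C^2}+R\|\theta(|\cdot|^2)\hat\varphi\|_{C^2}$. Then
\[
\limsup_n\big\|Q_F(s_n\pm\sigma)\,e^{\mp i\sigma H_0}\varphi(\cdot-x_n)\big\|_2\lesssim A\sigma^{-c/2}.
\]
\end{lemma}

\begin{proof}
Let $\varphi_n=e^{\mp i\sigma H_0}\varphi(\cdot-x_n)$, and let $u_n$ and $u_n^\theta$ be the approximations of Lemma \ref{lem:mod} for $\varphi$ and $\Gamma_f\varphi$. They have the same phase. By \eqref{eq:D}, $\Gamma_fu_n-u_n^\theta\to0$ in $L^2$ as $|\tau|\to\infty$, uniformly in $n$. Applying $U(t,s_n\pm\sigma)$ gives
\begin{equation}\label{eq:transp}
\|Q_F(s_n\pm\sigma)\varphi_n\|_2\le\|Q_F(t)u_n(t-s_n)\|_2+CA\sigma^{-c}+o(1)
\end{equation}
as $t-s_n\to\pm\infty$.

For the minus sign take $t=0$. The operator $Q_F(0)$ is compact, and $u_n(-s_n)\rightharpoonup0$ because its supremum tends to $0$. The claim follows.

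For the plus sign, let $e_n=U(0,s_n+\sigma)\varphi_n$. In \eqref{eq:transp} we may replace $u_n$ by $U(t,0)e_n$. The operators $U(0,t)Q_F(t)^*Q_F(t)U(t,0)$ are nonnegative and bounded in trace norm. Along some sequence $t\to\infty$ they converge weakly to a compact operator $T$, with $0\le T\le4$. Thus
\[
\|Q_F(s_n+\sigma)\varphi_n\|_2\le\an{e_n,Te_n}^{1/2}+CA\sigma^{-c}.
\]
If $e_n\rightharpoonup e$ along a subsequence, then $\an{e_n,Te_n}\to\an{e,Te}\le4\|e\|_2^2$. For fixed $n$ and $n'\to\infty$,
\[
\an{e_n,e_{n'}}=\an{u_n(s_{n'}+\sigma-s_n),\varphi_{n'}}+O(A^2\sigma^{-c}).
\]
The first term tends to $0$, since $\varphi_{n'}$ is bounded in $L^1$. So $\|e\|_2^2\lesssim A^2\sigma^{-c}$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:A}}

If $V_\infty=0$, take $F(x)=x$. Lemma \ref{lem:norad} and weak convergence give
\[
\|Q_\infty(0)\varphi\|_2=\|Q_\infty(\sigma)e^{-i\sigma H_0}\varphi\|_2\lesssim\sigma^{-c/2}
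\]
for all large $\sigma$. So $Q_\infty=0$. It remains to show that $V_\infty$ is always stationary.

Fix $t_0\in\R$, and $\varphi,\psi$ such that $\hat\varphi,\hat\psi\in C_c^\infty$ have disjoint supports. Let $R$ be large and $\sigma=R^{10/c}$. For $g\in\{\varphi,\psi\}$ and $|v|\le R$, let $g_v(\tau)=e^{-i\tau H_0}(e^{iv\cdot x}g)$. Write $\E_v$ for the average with weight $R^{-2}\zeta(v/R)$, where $\zeta\in C_c^\infty(B(0,1))$ is a radial probability density.

Choose $\theta\in C_c^\infty(\R)$ with $|\theta|\le1$ and $\theta(E)=e^{-it_0E}$ on $[0,4R^2]$. Since $f:\R\to(0,1)$ is a diffeomorphism, $F=\theta\circ f^{-1}$ is admissible. We have $\Gamma_fg_v(\tau)=g_v(\tau+t_0)$.

We work with the translated solution $\gamma_n$, and evaluate $V_n$ and $Q_F$ at time $s+\tau$, for a fixed $s$. Since $|g_v(\tau,x)|=|g_0(\tau,x-2\tau v)|$,
\begin{equation}\label{eq:cook}
\big(\E_v\|V_n\,g_v(\tau')\|_2^2\big)^{1/2}\lesssim\min\big(1,(R|\tau'|)^{-1}\big).
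\end{equation}
Therefore
\[
\mathcal C_n(v)=\sum_{g\in\{\varphi,\psi\}}\int_{-\sigma}^\sigma\big(\|V_ng_v(\tau)\|_2+\|V_ng_v(\tau+t_0)\|_2\big)d\tau
\]
satisfies $\E_v\mathcal C_n^2\lesssim R^{-2}\log^2R$.

Let $\mathcal B_n(v)$ be the sum of the norms of $Q_F\varphi_v(\tau)$ and $Q_F^*\psi_v(\tau+t_0)$ at $\tau=\pm\sigma$. Lemma \ref{lem:norad}, for $F$ and $\bar F$, applies with $A\lesssim R^3$. By Fatou's lemma, $\limsup_n\E_v\mathcal B_n^2\lesssim R^{-4}$.

The derivative of $U_n(s,s+\tau)Q_F\varphi_v(\tau)$ has norm at most $\|V_n\varphi_v(\tau)\|_2+\|V_n\varphi_v(\tau+t_0)\|_2$, and similarly for $Q_F^*\psi_v(\tau+t_0)$. So for $|\tau|\le\sigma$,
\[
\|Q_F\varphi_v(\tau)\|_2+\|Q_F^*\psi_v(\tau+t_0)\|_2\le\mathcal B_n+\mathcal C_n.
\]
Now integrate the identity
\[
i\pa_\tau\an{\psi_v(\tau+t_0),Q_F\varphi_v(\tau)}=\an{\psi_v(\tau+t_0),([V_n,\Gamma_f]+[V_n,Q_F])\varphi_v(\tau)}
\]
over $[-\sigma,\sigma]$. The integral of the $\Gamma_f$ term is $O(\mathcal B_n+\mathcal C_n(\mathcal B_n+\mathcal C_n))$. That term equals
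\[
\an{\psi_v(\tau+t_0),V_n\varphi_v(\tau+t_0)}-\an{\psi_v(\tau),V_n\varphi_v(\tau)}.
\]
Shift $\tau$ in the first summand. By \eqref{eq:cook} this costs $O((R\sigma)^{-1})$ after averaging. Let $n\to\infty$ and put $Z(t)=V_\infty(t-t_0)-V_\infty(t)$. For every $s$, we obtain
\[
\Big|\E_v\int_{-\sigma}^\sigma\an{\psi_v(\tau),Z(s+\tau)\varphi_v(\tau)}\,d\tau\Big|\lesssim\frac{\log^2R}{R^2}.
\]

Let $N_\tau=\overline{\psi_0(\tau)}\varphi_0(\tau)$. Its Fourier transform is bounded, and is supported in a fixed compact set that avoids $0$. With $\tau=u/R$, the last estimate becomes
\[
\Big|\int_{|u|\le R\sigma}\int\hat Z(s+u/R,k)\,\hat N_{u/R}(-k)\,\hat\zeta(2uk)\,dk\,du\Big|\lesssim\frac{\log^2R}R.
\]
The integrand decays rapidly in $u$, and $\int\hat\zeta(2uk)\,du=c_\zeta/|k|$ with $c_\zeta>0$. Let $R\to\infty$, in the sense of distributions in $s$. We get
\[
\int\hat Z(s,k)\hat N_0(-k)\,|k|^{-1}dk=0.
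\]
As $\hat\varphi$ concentrates at $0$, $\hat N_0(-k)$ tends to a multiple of $\overline{\hat\psi(k)}$. Since $\hat\psi\in C_c^\infty(\R^2\setminus\{0\})$ is arbitrary, $Z=0$. This holds for every $t_0$. \qed

\section{Stationary states}\label{sec:st}

\subsection{The response to a static potential}

\begin{lemma}\label{lem:static}
Let $V\in\bigcap_mH^m$ be real, $H=H_0+V$ and $Q_0=f(H)-f(H_0)$. Then $\an p^2Q_0\in\HS$ and $\Tr VQ_0\le0$. Moreover
\[
\rho[Q_0]=-\chi_0(p)V+N,\qquad N\in L^2,\qquad\|N\|_1\le C\|V\|_2^2,
\]
where $C$ depends only on $f$ and on a bound for $\|V\|_\infty$. For all $j$ and $r\ge1$,
\[
\|N\|_{L^2(r/2\le|x|\le2r)}\lesssim\|V\|_{L^4(r/8\le|x|\le8r)}^2+C_jr^{-j}.
\]
\end{lemma}

\begin{proof}
On the spectra of $H$ and $H_0$, $f$ agrees with a Schwartz function. The Helffer--Sj\"ostrand formula gives $Q_0=\int(\mathcal R-\mathcal R_0)\,d\nu(z)$, where $\mathcal R,\mathcal R_0$ are the resolvents and $\nu$ integrates all powers of $|z|$ and $1/|\operatorname{Im}z|$. Write
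\[
\mathcal R-\mathcal R_0=-\mathcal RV\mathcal R_0=-\mathcal R_0V\mathcal R_0+\mathcal R_0V\mathcal RV\mathcal R_0.
\]
Since $V\mathcal R_0\in\HS$, we get $\an p^2Q_0\in\HS$. The term linear in $V$ has density $-\chi_0(p)V$, and the last term has trace norm $O(\|V\|_2^2)$.

Let $g$ be supported in the smaller annulus, and let $m$ be the indicator of the larger one. The free resolvent kernel gives $\|(1-m)\mathcal R_0g\|_\HS\lesssim r^{-j}\|g\|_2$. So in $\Tr g\mathcal R_0V\mathcal RV\mathcal R_0$ we may replace both factors $V$ by $mV$. H\"older's inequality in $\mathfrak S^2\times\mathfrak S^4\times\mathfrak S^4$ bounds the result by $\|g\|_2\|mV\|_4^2$. With $m=1$ we get $N\in L^2$.

Finally let $P,P_0$ be the spectral projections of $H,H_0$ on $(-\infty,E]$. By the Birman--Solomyak formula, $PQ_0P_0$ is obtained from $PVP_0\in\HS$ by applying $\frac{f(a)-f(b)}{a-b}\le0$, where $a,b$ are left multiplication by $H$ and right multiplication by $H_0$. So $\Tr P_0VPQ_0\le0$. Let $E\to\infty$.
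\end{proof}

Let now $\gamma$ be a stationary state. The operator $D=\gamma-f(H)$ is Hilbert--Schmidt and commutes with $H$. Hence
\[
D=\sum_j\delta_j|\psi_j\rangle\langle\psi_j|,\qquad H\psi_j=E_j\psi_j,\qquad\sum_j\delta_j^2\an{E_j}<\infty,
\]
with $(\psi_j)$ orthonormal. Since $f(E_j)+\delta_j\in[0,1]$, we have $|\delta_j|\le1$. As in \eqref{eq:tail}, $\|\rho[B]\|_{\Hh}\lesssim\|B\an p\|_\HS$ when $B$ commutes with $H$. So $\rho[D]=\sum\delta_j|\psi_j|^2$ converges in $\Hh$. The equation becomes
\begin{equation}\label{eq:self}
V=\tilde w*(\rho[D]+N),\qquad\hat{\tilde w}=\frac{\hat w}{1+\hat w\chi_0}\in\mathcal S.
\end{equation}

\subsection{Estimates on annuli}

Let $\phi_r=\phi(\cdot/r)$ be supported in $r/2\le|x|\le2r$, with $\sum_r\phi_r^2=1$ for $|x|\ge1$. Sums and suprema in $r$ run over powers of $2$. Define
\begin{gather*}
y_r=\|\phi_r^2V\|_{\Hh},\qquad\e_r=\frac1r+r^{1/2}\sum_{r/C\le r'\le Cr}y_{r'},\\
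\mu_r(\psi)=\int_{r/C\le|x|\le Cr}|\psi|^2.
\end{gather*}
Here $C$ is an absolute constant, which we enlarge finitely many times, and $r$ is large. Note that $y_r\to0$. Below, $m$ is a smooth cut-off to an annulus $|x|\sim r$. By scaling, such functions are uniformly bounded multipliers on $\dot H^{\pm1/2}$.

We have $\|V\|_{L^4(\operatorname{supp}m)}\lesssim r^{-1/2}\e_r\le\e_r^{3/2}$. For $u=m\psi$, the Gagliardo--Nirenberg inequality gives
\[
\int|V||u|^2\lesssim\e_r^{3/2}\|u\|_2^{3/2}\|\nabla u\|_2^{1/2},\qquad\|Vu\|_2\lesssim\e_r^{3/2}\|u\|_2^{1/2}\|\nabla u\|_2^{1/2}.
\]
If $H\psi=E\psi$, the equation for $u$ then yields, for $j=1,2$,
\begin{equation}\label{eq:ell}
\begin{gathered}
\|\nabla^j(m\psi)\|_2\lesssim(|E|^{1/2}+\e_r)^j\mu_r(\psi)^{1/2},\\
\int|V||m\psi|^2\lesssim\e_r(|E|^{1/2}+\e_r)\mu_r(\psi).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:bil}
Let $\Gamma$ be a finite linear combination of the $|\psi_j\rangle\langle\psi_j|$, and let $m=1$ on $\operatorname{supp}\phi_r$. Put $A_0=\|m\Gamma m\|_\HS$ and $A_2=\|\nabla_{x,y}^2(m\Gamma m)\|_{L^2(\R^4)}+\e_r^2A_0$. Then
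\[
\|\phi_r^2\rho[\Gamma]\|_{\Hh}\lesssim r^{-1/2}(A_0A_2)^{1/2}.
\]
\end{lemma}

\begin{proof}
The relation $[H,\Gamma]=0$ reads $2\nabla_X\cdot\nabla_z\Gamma=(V(x)-V(y))\Gamma$. With $\Phi=\phi_r(x)\phi_r(y)$ and $W=mV$, we get $2\nabla_X\cdot\nabla_z(\Phi\Gamma)=S=S_1+S_2+S_3$, where
\[
S_1=(W(x)-W(y))\Phi\Gamma,\qquad S_2=2\nabla_z\Phi\cdot\nabla_X\Gamma,\qquad S_3=2\nabla_z\cdot(\Gamma\nabla_X\Phi).
\]
Take the Fourier transform in $X$ at $k=\kappa\omega$, and integrate along $z=t\omega$. This gives $2i\kappa\,\widehat{\Phi\Gamma}(\kappa\omega,0)=-\int_0^\infty\hat S(\kappa\omega,t\omega)\,dt$. By Plancherel in $\kappa$,
\[
\|\phi_r^2\rho[\Gamma]\|_{\Hh}^2\lesssim\int_{S^1}\int_\R\Big|\int_0^\infty\!\!\int_\R S(a\omega+b\omega^\perp,t\omega)\,db\,dt\Big|^2da\,d\omega.
\]

For $S_1$ use Cauchy--Schwarz in $(b,t)$ with the weights $t^{\pm1/2}$. The factor containing $\Phi\Gamma$ integrates in $(a,\omega)$ to at most $A_0^2$. For the other factor, note that for $u$ defined on $\R$,
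\[
\int_0^\infty|u(t)-u(-t)|^2\frac{dt}t\lesssim\iint\frac{|u(t)-u(t')|^2}{|t-t'|^2}\,dt\,dt'\lesssim\|u\|_{\Hh(\R)}^2.
\]
The first inequality follows by comparing $u(\pm t)$ with $u(t')$ and averaging over $|t'|\le t$. Apply this on each line parallel to $\omega$, and integrate in $b$. The factor containing $W$ is then $\lesssim\|W\|_{\Hh}^2\lesssim\e_r^2/r$, for all $(a,\omega)$. So $S_1$ contributes $O(\e_r^2A_0^2/r)$.

For $S_2$ argue in the same way, using $|\nabla_z\Phi|\lesssim t/r^2$ and $|b|,t\lesssim r$. It contributes $O(r^{-1}\|\nabla(m\Gamma m)\|_2^2)=O(A_0A_2/r)$.

For $S_3$, Cauchy--Schwarz in $b$ gives the bound
\[
r\int_{\R^2}\Big\|\int_0^\infty S_3(X,t\omega)\,dt\Big\|_{L^2(S^1)}^2dX.
\]
Expand $g\in C_c^\infty(\R^2)$ in angular harmonics, and use the Bessel identity $\int_0^\infty J_n(t\varrho)\,dt=1/\varrho$ for $n\ge0$. This gives
\[
\Big\|\int_0^\infty g(t\,\cdot)\,dt\Big\|_{L^2(S^1)}\lesssim\int_0^\infty\|\hat g(\varrho\,\cdot)\|_{L^2(S^1)}\,d\varrho.
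\]
If $g=\operatorname{div}g_1$, the right side is $\lesssim\|g_1\|_2^{1/2}\|\nabla^2g_1\|_2^{1/2}$ by Cauchy--Schwarz. With $g_1=\Gamma\nabla_X\Phi$, the contribution of $S_3$ is $O(r\cdot r^{-2}A_0A_2)$.
\end{proof}

\begin{lemma}\label{lem:vir}
If $\psi=\psi_j$ and $E=E_j$, then for $R\ge2r$,
\[
|E|\int_{r\le|x|\le R}|\psi|^2\lesssim\sum_{r'\ge r/C}\min\Big(1,\frac R{r'}\Big)\,\e_{r'}(|E|^{1/2}+\e_{r'})\,\mu_{r'}(\psi).
\]
\end{lemma}

\begin{proof}
Let $a$ be radial and convex, with $a=0$ for $|x|\le r/4$, $a''=1$ on $[r/3,2R]$ and $a''=0$ beyond $4R$. We can require $|\nabla^ja|\lesssim\min(|x|,R)|x|^{1-j}$ for $j\ge1$. The virial identity is
\[
4\int\nabla\bar\psi\cdot\nabla^2a\,\nabla\psi=\int\Delta^2a\,|\psi|^2+2\int\nabla a\cdot\nabla V\,|\psi|^2.
\]
Its left side controls $\int_{r/2\le|x|\le2R}|\nabla\psi|^2$. Lemma \ref{lem:bil} and \eqref{eq:ell} give
\[
\|\phi_{r'}^2|\psi|^2\|_{\Hh}\lesssim r'^{-1/2}(|E|^{1/2}+\e_{r'})\mu_{r'}(\psi).
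\]
On the annulus $|x|\sim r'$, pair this with $\nabla a\cdot\nabla V$, whose localisation is $O(\min(r',R)r'^{-1/2}\e_{r'})$ in $\dot H^{-1/2}$. The term with $\Delta^2a$ is handled by $\e_{r'}\ge1/r'$. So the kinetic energy obeys the stated bound.

Finally multiply $H\psi=E\psi$ by $\zeta^2\bar\psi$, where $\zeta=1$ on $r\le|x|\le R$ and $\zeta$ is supported in $r/2\le|x|\le2R$. Integrate, and use \eqref{eq:ell} for the term with $V$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:B}}

Split $D=\sum_vD_v$ over $v=1,2,4,\dots$. Here $D_1$ contains the $j$ with $|E_j|\le4$, and for $v\ge2$, $D_v$ contains those with $v^2<|E_j|\le4v^2$. Write $j\in v$ for these indices, and set
\[
b_v^2=\sum_{j\in v}\delta_j^2,\qquad b_{v,r}^2=\sum_{j\in v}\delta_j^2\mu_r(\psi_j).
\]
We have $\sum v^2b_v^2<\infty$, and $b_{v,r}\to0$ as $r\to\infty$. In particular $\sum_vb_{v,r}\to0$.

Apply Lemma \ref{lem:bil} to the partial sums of $D_v$. By \eqref{eq:ell} and orthonormality,
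\[
A_0\lesssim b_{v,r},\qquad A_2^2\lesssim\sum_{j\in v}\delta_j^2(|E_j|+\e_r^2)^2\mu_r(\psi_j).
\]
In \eqref{eq:self}, sources outside $|x|\sim r$ contribute $O(r^{-10})$ to $y_r$. By Lemma \ref{lem:static}, $N$ contributes $o(1)r^{-1/2}\e_r+O(r^{-10})$. Hence, as $r\to\infty$,
\begin{equation}\label{eq:boot}
r^{1/2}y_r\lesssim\sum_vb_{v,r}^{1/2}\Big(\sum_{j\in v}\delta_j^2E_j^2\mu_r(\psi_j)\Big)^{1/4}+o(1)\e_r+r^{-9}.
\end{equation}

\emph{Step 1: $\e_r$ is bounded.} For $R$ large, let $\Lambda=1+\sup_r\min(r,R)^{1/2}y_r<\infty$, and $\Lambda_r=\Lambda\max(1,r/R)^{1/2}$. Then $\e_r\lesssim\Lambda_r$. Lemma \ref{lem:vir}, on an annulus $|x|\sim r$, gives
\[
|E_j|\mu_r(\psi_j)\lesssim\Lambda_r(|E_j|^{1/2}+\Lambda_r).
\]
Therefore $v^2b_{v,r}^2\lesssim\min(v^2,\Lambda_rv+\Lambda_r^2)b_v^2\lesssim\Lambda_rv\,b_v^2$. The sum in \eqref{eq:boot} is
\[
\lesssim\sum_vv\,b_{v,r}\lesssim\Lambda_r^{1/2}\sum_vv^{1/2}b_v\lesssim\Lambda_r^{1/2}.
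\]
So $\Lambda\le C_1\Lambda^{1/2}+\Lambda/2$, with $C_1$ independent of $R$. Let $R\to\infty$.

\emph{Step 2: decay.} Let $\bar\e(r)=\sup_{r'\ge r}\e_{r'}$ and $T_j(r)=\int_{|x|\ge r}|\psi_j|^2$. Lemma \ref{lem:vir} with $R\to\infty$ gives
\[
|E_j|^{1/2}T_j(r)\lesssim\bar\e(r/C)\,T_j(r/C).
\]
(When $|E_j|^{1/2}\le\bar\e(r/C)$ this is trivial.) Four iterations give $E_j^2\mu_r(\psi_j)\lesssim\bar\e(r/C)^4$. Since $\sum_v(b_{v,r}b_v)^{1/2}\to0$, \eqref{eq:boot} becomes
\[
\bar\e(r)\le o(1)\,\bar\e(r/C)+O(1/r).
\]
By induction $\bar\e(r)\lesssim1/r$, so $y_r\lesssim r^{-3/2}$. Interpolation with $H^m$ for large $m$ gives $V=O(|x|^{-5/4})$. By Kato's theorem, all $E_j\le0$.

\emph{Step 3: the threshold.} Let $\rho_b$ be the sum of finitely many $|\psi_j|^2$. Since $E_j\le0$, \eqref{eq:LT} gives
\[
K_{\rm LT}\|\rho_b\|_2^2\le-\int V\rho_b\le\|V\|_2\|\rho_b\|_2.
\]
Thus $\|\rho[D]\|_2\le\sup_j|\delta_j|\,\|V\|_2/K_{\rm LT}$. Using $\hat w\ge0$ and $\Tr VQ_0\le0$,
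\[
\|V\|_2^2\le\|\hat w\|_\infty\int V\rho_Q\le\|\hat w\|_\infty\int V\rho[D]\le\frac{\|\hat w\|_\infty\sup_j|\delta_j|}{K_{\rm LT}}\|V\|_2^2.
\]
This is the last claim. \qed

\section{Proof of Theorems \ref{th:1} and \ref{th:2}}\label{sec:end}

Let $\gamma_\infty$ be a limit solution. By Proposition \ref{pr:A}, it evolves under the fixed operator $H=H_0+V_\infty$. Any weak limit $\bar\gamma$ of $T^{-1}\int_0^T\gamma_\infty(t)\,dt$, as $T\to\infty$, commutes with $H$. By \eqref{eq:tail}, it is a stationary state with potential $V_\infty$.

Since $f'$ is a Schwartz function, $\|f(H)-f(H_0)\|\le C(f)\|V_\infty\|_\infty$. If $V_\infty\ne0$, Proposition \ref{pr:B} therefore gives
\begin{equation}\label{eq:gap}
\frac{K_{\rm LT}}{\|\hat w\|_\infty}\le\|\bar\gamma-f(H)\|\le\min\big(1,\ \|\bar\gamma-\gamma_f\|_\HS+C(f)\|V_\infty\|_{H^2}\big).
\end{equation}

Let $V_s(t)=s^{-1}\int_t^{t+s}V$. For each $s>0$,
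\[
\sup_{0\le t'\le1}\|V_s(t+t')-V_1(t)\|_\infty\to0\qquad\text{as }t\to\infty.
\]
Otherwise, centring at points where this fails, we would find a limit solution with a time-dependent potential. With \eqref{eq:equi}, we deduce
\begin{equation}\label{eq:avg}
\int_0^1\|V(t+t')-V_1(t)\|_\infty\,dt'\to0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:2}]
Suppose that $V^1,\dots,V^J$ have been obtained from limit solutions $\gamma^j$ centred at $(t_n,x_n^j)$, and that
\[
V_1(t_n)-\sum_{j\le J}V^j(\cdot-x_n^j)
\]
does not tend to $0$ uniformly. Choose $x_n^{J+1}$ where its modulus stays away from $0$, along a subsequence. This difference tends to $0$ locally uniformly around each $x_n^j$, so $|x_n^{J+1}-x_n^j|\to\infty$. The limit solution centred at $(t_n,x_n^{J+1})$ then has a potential $V^{J+1}\ne0$.

Weak limits along mutually diverging translations are asymptotically orthogonal. By \eqref{eq:apriori}, for every $t$,
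\[
\sum_j\big(\|\gamma^j(t)-\gamma_f\|_\HS^2+\|V^j\|_{H^2}^2\big)\le C(f,w)\mathcal F.
\]
The same bound holds for the averages $\bar\gamma^j$, taken along a common sequence $T\to\infty$. By \eqref{eq:gap}, the procedure stops with $J\le C(f,w)\mathcal F$. Now \eqref{eq:avg} gives the decomposition. The last assertion is in Proposition \ref{pr:B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
Under either assumption, \eqref{eq:gap} is impossible: in the first case because $K_{\rm LT}>4$, and in the second by \eqref{eq:apriori}. So every limit solution has $V_\infty=0$. By Proposition \ref{pr:A}, it equals $\gamma_f$. This holds for all sequences $t_n\to\infty$ and $x_n$, which gives the first limit and $\|V_1(t)\|_\infty\to0$. The second limit follows from \eqref{eq:avg}.
\end{proof}

\section{Example of a stationary state for a strong repulsion}\label{sec:ex}

\begin{proposition}
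For all $\beta>0$ and $\mu\in\R$, there is a radial $w$ with $0\le\hat w\in C_c^\infty$ for which \eqref{eq:H} has a stationary state with $V\ne0$.
\end{proposition}

\begin{proof}
The normalised Gaussian satisfies $\|\nabla u\|_2^2=2\pi\|u\|_4^4$, but does not solve the associated Euler--Lagrange equation. So there are $0<g<4\pi$ and a radial $u$ with $\|u\|_2=1$ and $\|\nabla u\|_2^2<\frac g2\|u\|_4^4$. Let $\zeta\in C_c^\infty$ be radial, with $0\le\zeta\le1$ and $\zeta(0)=1$. Minimise
\[
\|\nabla\psi\|_2^2-\frac g{8\pi^2}\int\zeta\,\big|\widehat{|\psi|^2}\big|^2
\]
over radial $\psi$ with $\|\psi\|_2\le1$. The functional is bounded below, and is negative on wide dilates of $u$. The embedding $H^1_{\rm rad}\subset L^4$ is compact, so there is a minimiser, and it has norm $1$. Replacing $\hat\psi$ by $|\hat\psi|$, we may assume $\hat\psi\ge0$.

With $m=\widehat{|\psi|^2}$, we have $(H_0+W)\psi=E\psi$, where $\hat W=-g\zeta m$ and $E<0$. In Fourier variables this equation shows that $\hat\psi>0$ everywhere, so $m>0$. The function $\psi$ decays exponentially, so $\hat W\in C_c^\infty$.

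For small $\lambda$, set $V=\lambda^2W(\lambda\,\cdot)$, $\psi_\lambda=\lambda\psi(\lambda\,\cdot)$ and
\[
\gamma=f(H_0+V)-f(\lambda^2E)|\psi_\lambda\rangle\langle\psi_\lambda|.
\]
Then $0\le\gamma\le1$, and $\gamma$ commutes with $H_0+V$. By Lemma \ref{lem:static}, $Q\an p\in\HS$, the radial function $\hat\rho_Q$ is real and smooth, and
\[
\hat\rho_Q(\lambda k)=\big(g\chi_0(\lambda k)\zeta(k)-f(\lambda^2E)\big)m(k)+O(\lambda^2).
\]
As $\lambda\to0$, this converges to $f(0)\big(\frac g{4\pi}\zeta(k)-1\big)m(k)<0$, uniformly on $\operatorname{supp}\zeta$. So for small $\lambda$, $\hat\rho_Q<0$ near the support of $\hat V\le0$. Define $\hat w=\hat V/\hat\rho_Q$ there, and $\hat w=0$ elsewhere. Then $0\le\hat w\in C_c^\infty$ and $V=w*\rho_Q$.
\end{proof}

\end{document}
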